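\documentclass[a4paper,11pt]{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{{\mathbb{A}}}
\newcommand{\Aut}{{\mathcal{A}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\Eis}{{\operatorname{Eis}}}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\I}{{\mathcal{I}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\MM}{{\mathbb{M}}}
\newcommand{\n}{{\mathbf{n}}}
\newcommand{\NN}{{\mathbb{N}}}
\newcommand{\oo}{{\mathfrak{o}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
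\newcommand{\Qpb}{{\overline{\mathbb{Q}}_p}}
\newcommand{\tr}{{\operatorname{tr}}}
\newcommand{\XX}{{\mathbb{X}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Zpb}{{\overline{\mathbb{Z}}_p}}

\begin{document}
\setcounter{section}{-1}

{\Large\bf Integral Hecke modules and invariant norms}\\[4ex]
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field $K$ of residue characteristic $p$. If a smooth $\Qpb$-representation of $G$ of finite length carries an invariant norm then all of its Hecke modules contain stable lattices. We study the converse, a question of Dat and Vign\'eras. If $K$ has characteristic $p$ we prove it for all standard representations of $G$, which is the analog of the Breuil-Schneider conjecture, and for all irreducible representations of $\GL_n(K)$. There is no restriction on $p$ or on the ramification, and our norms have admissible completions. If $K$ is any finite extension of $\Qp$ and if $n\geq 3$ then we show that the converse fails for irreducible representations of $\GL_n(K)$.

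\tableofcontents


\section{Introduction}\label{section_0}

Let $K$ be a non-archimedean local field of residue characteristic $p$ and let $G$ be the group of $K$-rational points of a connected reductive group $\GG$. Let $E$ be a finite extension of $\Qp$ with valuation ring $\oo_E$. If $J\subseteq G$ is a compact open subgroup then the smooth $\oo_E$-linear representations of $G$ are related to the modules over the Hecke algebra $H_J=\oo_E[J\backslash G/J]$ by the adjoint functors
\begin{equation}\label{adjunction}
M\mapsto\oo_E[G/J]\otimes_{H_J}M\qquad\mbox{and}\qquad V\mapsto V^J.
\end{equation}
After inverting $p$ these functors are well understood. Modulo $p$ they are not, even if $J$ is a pro-$p$ Iwahori subgroup. In that case Dupr\'e and Kohlhaase showed for split groups that at least the Gorenstein projective Hecke modules are realized by representations (cf.\ \cite{DK}, \S5).

The most basic question about (\ref{adjunction}) over $\oo_E$ is whether lattices in Hecke modules give rise to lattices in representations. A smooth $E$-linear representation $V$ of finite length is called {\it integral} if it has a $G$-invariant norm. It is called {\it locally integral} if $V^J$ contains an $H_J$-stable lattice for every $J$. The first property implies the second. Dat showed that the second is an explicit condition on the Jacquet modules of $V$ (cf.\ \cite{Dat}). Whether the two are equivalent is a question of Dat and Vign\'eras (cf.\ \cite{Vig2}, \S7). It is closely related to the conjecture of Breuil and Schneider in the $p$-adic Langlands program (cf.\ \cite{BS} and \cite{Hu}). For smooth representations this conjecture says that if $K$ has characteristic zero then every locally integral {\it standard} representation of $\GL_n(K)$ is integral.

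Local methods give a positive answer for the tamely ramified principal series of $\GL_2$ over $K$ or over a division algebra (cf.\ \cite{Vig1}, \cite{KS} and \cite{NS}). Gro{\ss}e-Kl\"onne treated the universal unramified modules of split groups with connected center over $\Qp$ for large $p$, and he constructed Hecke lattices in the tamely ramified principal series of $\GL_n(K)$ (cf.\ \cite{GK1} and \cite{GK2}). In characteristic zero, global methods apply to the discrete series and to the points of automorphic components of deformation rings (cf.\ \cite{Sor} and \cite{CEG}).

In this article we prove the following three results.
\begin{itemize}
\item If $K$ has characteristic $p$ and if $\GG$ is arbitrary then every locally integral standard representation of $G$ is integral (cf.\ Theorem \ref{main_standard}).
\item If $K$ has characteristic $p$ then every locally integral irreducible representation of $\GL_n(K)$ is integral (cf.\ Theorem \ref{main_GLn}).
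\item If $K$ has characteristic zero and if $n\geq 3$ then $\GL_n(K)$ has irreducible unramified representations which are locally integral but not integral (cf.\ Theorem \ref{main_counterexample}).
\end{itemize}
The first is the equal characteristic form of the Breuil-Schneider conjecture for all reductive groups. In the first two cases we even obtain admissible unitary completions. The last two show that for irreducible representations of $\GL_n(K)$ with $n\geq 3$ the answer to the question of Dat and Vign\'eras is positive precisely if $K$ has characteristic $p$.

In \S\ref{section_1} we recall Dat's criterion. For the representations in the first two results we deduce from it a bound on the central character of the inducing data.

In \S\ref{section_2} we realize $K$ as a completion of a global function field. It is a familiar idea to obtain invariant norms from the supremum norm on automorphic forms (cf.\ \cite{Sor}, for example). One normally uses compact adelic quotients, on which every form is bounded but the spectrum is discrete. We use non-compact quotients instead. Our main observation is that over a function field an automorphic form is $p$-adically bounded as soon as the exponents of its constant terms are $p$-adic integers (cf.\ Proposition \ref{bounded}). This makes the continuous spectrum available.

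It remains to embed a given representation into a space of automorphic forms. A realization as a subquotient would not suffice because norms do not pass to quotients. In \S\ref{section_3} we globalize discrete series representations by a limit multiplicity argument and then embed standard representations by means of Eisenstein series with sufficiently regular cuspidal data. In \S\ref{section_4} we use the leading terms of Eisenstein series with residual data on $\GL_n$. The irreducible subrepresentations of their images are identified by comparing Bernstein-Zelevinsky derivatives at two places.

The counterexamples in \S\ref{section_5} are degenerate principal series. An invariant norm would prescribe the size of the characteristic function of every coset of a lattice in $K^2$. In characteristic zero there are congruences between these functions which make this impossible. We find them by the interpolation method which Arsovski introduced for the $p$-adic Kakeya conjecture (cf.\ \cite{Ars}).

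Two problems are left open. In characteristic $p$ we do not treat the non-standard irreducible representations of groups other than $\GL_n$, nor general representations of finite length. In characteristic zero our results neither prove nor contradict the Breuil-Schneider conjecture because the representations in \S\ref{section_5} are not standard.

{\bf Notation and conventions.} We write $\oo$, $\varpi$ and $q$ for the valuation ring, a uniformizer and the residue cardinality of $K$, and $|\cdot|_K$ for its normalized absolute value. The symbol $|\cdot|$ always means the absolute value of $\Qpb$ with $|p|=p^{-1}$. Representations are smooth and $\Qpb$-linear unless stated otherwise. We fix a field isomorphism $\Qpb\cong\mathbb{C}$. It gives a meaning to $q^{1/2}$, to temperedness and to Eisenstein series. The complex absolute value is written $|\cdot|_\infty$. If $P=MN$ is a parabolic subgroup then $\delta_P$ is its modulus character, $i_P$ is normalized induction, $V_N$ is the unnormalized Jacquet module and $A_M$ is the group of points of the maximal split central torus of $M$. The central character of an irreducible representation $\tau$ is denoted by $\omega_\tau$.


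\section{Locally integral representations}\label{section_1}

In this section the characteristic of $K$ is arbitrary. Every representation $V$ of finite length has a model $V_E$ over some finite extension $E$ of $\Qp$. Let $\varpi_E$ be a uniformizer of $E$.

\begin{defin}\label{integral}
Let $V$ be a representation of $G$ of finite length.
\begin{itemize}
\item[(i)]$V$ is {\it integral} if some model $V_E$ has a $G$-invariant non-archimedean norm.
\item[(ii)]$V$ {\it has an admissible completion} if there is such a norm whose unit ball $V_E^0$ has the property that $V_E^0/\varpi_EV_E^0$ is an admissible representation of $G$.
\item[(iii)]$V$ is {\it locally integral} if for every compact open subgroup $J$ the double coset operators $[JgJ]$ with $g\in G$ form a bounded subset of $\mathrm{End}(V^J)$.
\end{itemize}
\end{defin}

Condition (iii) says that $V_E^J$ contains an $H_J$-stable lattice. Clearly, (ii) implies (i) and (i) implies (iii).

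Given an element $z$ of a split torus of $G$ let $d(z)\in q^{\Z_{\geq 0}}$ be the product of the numbers $\max(1,|\alpha|_K)$ where $\alpha$ runs through the eigenvalues of $z$ on $\mathrm{Lie}(G)$, counted with multiplicities. We have $d(z)=d(z^{-1})$. If $P=MN$ is parabolic let $A_P^+$ be the set of all $z\in A_M$ whose eigenvalues on $\mathrm{Lie}(N)$ satisfy $|\alpha|_K\geq 1$. On this set $d$ agrees with $\delta_P$. The characters of $A_M$ occurring in $V_N$ are called the {\it exponents} of $V$ along $P$. The following criterion is taken from \cite{Dat}. We recall the argument in order to fix the normalizations.

\begin{prop}[Dat]\label{Dat}
A representation $V$ of finite length is locally integral if and only if $|\chi(z)|\geq|d(z)|$ for all parabolic subgroups $P$, all exponents $\chi$ of $V$ along $P$ and all $z\in A_P^+$.
\end{prop}

\begin{proof}
Fix a maximal split torus and a minimal parabolic subgroup containing it. Let $\Lambda^+$ be the finitely generated monoid of all $\lambda(\varpi)^{-1}$ with $\lambda$ a dominant cocharacter. There are arbitrarily small compact open subgroups $J$ having an Iwahori decomposition for all standard $P=MN$. Let $e_J$ be the projection onto $V^J$. The operators $T_z=[Jz^{-1}J]=d(z)e_Jz^{-1}$ on $V^J$ depend multiplicatively on $z\in\Lambda^+$. If $z\in A_P^+$ then the surjection $V^J\to(V_N)^{J\cap M}$ transforms $T_z$ into $d(z)z^{-1}$. If $M$ is the centralizer of $z$ then $T_z$ is nilpotent on its kernel (cf.\ \cite{Cas}, \S4.1). Thus, the inequalities hold if and only if for all these $J$ the eigenvalues of all $T_z$ lie in $\Zpb$, i.e.\ if and only if the monoid $\{T_z\}_{z\in\Lambda^+}$ is bounded. In particular, they are necessary.

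Conversely, write $G=\Omega(\Lambda^+)^{-1}\Omega$ with $\Omega$ compact and let $J'$ be any compact open subgroup. If $J$ is small enough then $e_{J'}ge_{J'}=(e_{J'}\omega e_J)(e_Jz^{-1}e_J)(e_J\omega'e_{J'})$ for all $g=\omega z^{-1}\omega'$. The two outer factors and the ratio $(J'gJ':J')/d(z)$ take only finitely many values. Therefore, the operators $[J'gJ']$ are bounded if the $T_z$ are.
\end{proof}

\begin{defin}\label{bounded_pair}
Let $\tau$ be an irreducible representation of a Levi subgroup $M$ of $G$. The pair $(M,\tau)$ is called {\it bounded} if $|\omega_\tau(z)d(z)^{1/2}|\leq 1$ for all $z\in A_M$.
\end{defin}

Recall that a {\it standard representation} is one of the form $V=i_{P'}\tau'$ where $P'=M'N'$ and where $\tau'$ is irreducible and essentially tempered with $|\omega_{\tau'}|_\infty$ in the open positive chamber of $P'$. There is an essentially square integrable representation $\tau$ of a Levi subgroup $M\subseteq M'$ such that $\tau'$ is a direct summand of the representation of $M'$ induced from $\tau$ along any parabolic subgroup with Levi factor $M$ (cf.\ \cite{Wal}, \S III.4). We call $(M,\tau)$ the {\it discrete support} of $V$.

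\begin{lem}\label{necessary}
\begin{itemize}
\item[(i)]If $V$ is irreducible with bounded supercuspidal support then $|d(z)|\leq|\chi(z)|\leq 1$ for all $P$, $\chi$ and $z$ as in Proposition \ref{Dat}. In particular, $V$ is locally integral.
\item[(ii)]The discrete support of a locally integral standard representation is bounded.
\end{itemize}
\end{lem}

\begin{proof}
If $(M,\sigma)$ is the supercuspidal support in (i) then $\chi(z)=\omega_\sigma(z')d(z')^{1/2}$ for some conjugate $z'\in A_M$ of $z$. Now apply the definition to $z'$ and to its inverse.

As for (ii) let $z\in A_M$ and choose a parabolic subgroup $Q$ of $G$ with Levi factor $M$ such that $z^{-1}\in A_Q^+$. By the geometric lemma the normalized Jacquet module of $V$ along $Q$ has that of $\tau'$ along $Q\cap M'$ as a subquotient (cf.\ \cite{BZ}, 2.12). The latter surjects onto $\tau$. Hence $\omega_\tau\delta_Q^{1/2}$ is an exponent of $V$, and Proposition \ref{Dat} gives $|\omega_\tau(z)^{-1}d(z)^{1/2}|\geq|d(z)|$.
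\end{proof}

Now let $G=\GL_n(K)$ and $\rho=(\frac{n-1}{2},\ldots,\frac{1-n}{2})\in\mathbb{R}^n$. The {\it slope} of a supercuspidal representation $\sigma$ of $\GL_m(K)$ is the number $s$ with $|\omega_\sigma(\varpi^{-1})|=|q|^{ms}$. The {\it slope vector} $x\in\mathbb{R}^n$ of a supercuspidal representation $\sigma_1\otimes\ldots\otimes\sigma_k$ of $\prod_i\GL_{n_i}(K)$ is obtained by repeating the slope of each $\sigma_i$ exactly $n_i$ times. If $z=\mathrm{diag}(\varpi^{a_1},\ldots,\varpi^{a_n})$ then $\log_qd(z)=2\max_{w\in S_n}\langle w\rho,a\rangle$. Consequently, the supercuspidal pair is bounded if $x$ lies in the convex hull of $S_n\rho$.

\begin{lem}\label{polytope}
If $V$ is a locally integral irreducible representation of $\GL_n(K)$ then the slope vector of its supercuspidal support lies in the convex hull of $S_n\rho$.
\end{lem}

\begin{proof}
Embed $V$ into $\sigma_1\times\ldots\times\sigma_k$. If the slope of $\sigma_{i+1}$ exceeds that of $\sigma_i$ by more than one then $\sigma_i\times\sigma_{i+1}$ is irreducible and isomorphic to $\sigma_{i+1}\times\sigma_i$ (cf.\ \cite{Zel}, Theorem 4.2). After finitely many interchanges we may therefore assume $x_{j+1}-x_j\leq 1$ for all $j$. Put $S_j=\sum_{i\leq j}(\rho_i-x_i)$ and $D_j=S_{j-1}-2S_j+S_{j+1}=-1-(x_{j+1}-x_j)$. Applying Proposition \ref{Dat} to the center and to $\mathrm{diag}(\varpi^{-1}1_j,1_{n-j})$ gives $S_n=0$ and $S_j\geq 0$ whenever $j$ is the end of a block. Inside a block $S$ is concave. Altogether,
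\[
S_0=S_n=0,\qquad S_j\geq 0\quad\mbox{and}\quad D_j\geq-2\quad\mbox{for }0<j<n.
\]
These conditions imply $S_j\leq j(n-j)$, hence define a compact polytope in $\mathbb{R}^{n-1}$. We determine its vertices as in \cite{CKM}. If $S_j=0$ then $D_j\geq 0$. Since at least $n-1$ of the inequalities are equalities at a vertex, exactly one of $S_j=0$ and $D_j=-2$ holds there for each $j$. Between two consecutive zeros of $S$ the coordinates of $x$ then increase in steps of one and have the same sum as those of $\rho$. Thus, they are the coordinates of $\rho$ in reverse order, and the vertex lies in $S_n\rho$.
\end{proof}


\section{Bounded automorphic forms}\label{section_2}

In \S\ref{section_2}, \S\ref{section_3} and \S\ref{section_4} we assume that $K$ has characteristic $p$.

\begin{lem}\label{model}
There is a global function field $\K$ with a place $v$ such that $\K_v=K$, and a model of $\GG$ over $\K$ whose $\K$-rank is equal to its $K$-rank.
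\end{lem}

\begin{proof}
A model over some $\K$ exists by \cite{GL}, \S3. We are free to replace $\K$ by a finite separable extension contained in $K$. The variety of maximal tori of $\GG$ is smooth. Therefore, its points over these extensions are dense in its $K$-points, on which $G$ has open orbits. We may thus assume that some maximal $\K$-torus contains a maximal $K$-split torus. Finally, replace $\K$ by a decomposition field of $v$ in the splitting field of this torus.
\end{proof}

We fix such a model and continue to denote it by $\GG$. Let $\A$ be the ring of adeles of $\K$. For a place $u$ we write $G_u=\GG(\K_u)$ and let $\oo_u$, $\varpi_u$, $q_u$ and $\A^u$ have their usual meaning. Let $\Aut$ be the space of functions $\GG(\K)\backslash\GG(\A)\to\Qpb$ which are right invariant under some compact open subgroup. The group $G=G_v$ acts on $\Aut$ by right translation.

Fix a maximal split torus $\mathbb{S}$ and a minimal parabolic subgroup $\PP_0\supseteq\mathbb{S}$ over $\K$, with simple roots $\alpha_1,\ldots,\alpha_e$. Choose cocharacters $\lambda_1,\ldots,\lambda_e$ of $\mathbb{S}$ such that $\langle\alpha_i,\lambda_j\rangle$ is positive for $i=j$ and zero otherwise. Let $\lambda_{e+1},\ldots,\lambda_{e'}$ generate the central cocharacters as a monoid. Denote by $\PP_i=\MM_i\NN_i$ the standard parabolic subgroup defined by $\lambda_i$, so that $\PP_i=\GG$ for $i>e$. The constant term of $\phi\in\Aut$ along $\PP_i$ is
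\[
\phi_{\PP_i}(g)=\int_{\NN_i(\K)\backslash\NN_i(\A)}\phi(yg)\,dy
\]
where the total volume is one. The integral is a finite sum with rational coefficients.

Let $u$ be any place. We set $z_i=\lambda_i(\varpi_u)^{-1}\in G_u$ and $z^\n=\prod_iz_i^{n_i}$ for $\n\in\Z_{\geq 0}^{e'}$. By reduction theory there is a compact subset $\Omega\subseteq\GG(\A)$ with
\begin{equation}\label{reduction}
\GG(\A)=\bigcup_\n\GG(\K)z^\n\Omega.
\end{equation}
Indeed, $\GG(\A)$ is the union of the sets $\GG(\K)\Omega_0z^\n\Omega_1$ for suitable compact sets $\Omega_0\subseteq\PP_0(\A)$ and $\Omega_1\subseteq\GG(\A)$ (cf.\ \cite{Spr} and \cite{MW2}, I.2.1), and the sets $z^{-\n}\Omega_0z^\n$ lie in a fixed compact set.

Fix a faithful representation of $\GG$ and a basis of $\mathbb{S}$-eigenvectors. For $m\geq 0$ let $J_{u,m}\subseteq G_u$ be the corresponding principal congruence subgroup of level $\varpi_u^m$. Given a compact open subgroup $J^u$ of $\GG(\A^u)$ put $J(m)=J_{u,m}J^u$. We need the following quantitative form of the classical fact that far out in a cusp an automorphic form agrees with its constant term (cf.\ \cite{MW2}, I.2.7).

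\begin{lem}\label{cusp}
Given $J^u$ and a compact set $\Omega\subseteq\GG(\A)$ there is an integer $c\geq 0$ with the following property. If $x\in z^\n\Omega$ and $n_i\geq m+c$ then
\[
\NN_i(\A)=\NN_i(\K)\cdot(\NN_i(\A)\cap xJ(m)x^{-1}).
\]
In particular, any function on $\GG(\K)\backslash\GG(\A)/J(m)$ is constant on $\NN_i(\A)xJ(m)$.
\end{lem}

\begin{proof}
There are $c_0$ and a compact open subgroup $J'$ of $\GG(\A^u)$ such that $J_{u,m+c_0}J'\subseteq\omega J(m)\omega^{-1}$ for all $m$ and all $\omega\in\Omega$. The split unipotent group $\NN_i$ satisfies strong approximation and has a compact adelic quotient. Hence $\NN_i(\A)=\NN_i(\K)D(\NN_i(\A^u)\cap J')$ for a compact set $D\subseteq\NN_i(\K_u)$. For $y\in D$ conjugation by $z^{-\n}$ multiplies each non-zero matrix entry of $y-1$ by an element of valuation at least $n_i$. Therefore, $z^{-\n}Dz^\n\subseteq J_{u,m+c_0}$ once $n_i-m$ is large enough.
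\end{proof}

For the next definition we take $u=v$. We say that $\phi\in\Aut$ has {\it integral exponents} if for every $1\leq i\leq e'$ there is a monic polynomial $Q_i=\sum_ja_{ij}X^j\in\Zpb[X]$ with
\begin{equation}\label{recurrence}
\sum_ja_{ij}\,\phi_{\PP_i}(z_i^jg)=0\quad\mbox{for all }g\in\GG(\A).
\end{equation}

\begin{prop}\label{bounded}
If $\phi\in\Aut$ has integral exponents then its values form a bounded subset of a finite extension of $\Qp$.
\end{prop}

\begin{proof}
Let $\Omega$ be as in (\ref{reduction}). By Lemma \ref{cusp} there is a constant $c$ such that $\phi(z^\n\omega)=\phi_{\PP_i}(z^\n\omega)$ for $\omega\in\Omega$ and $n_i\geq c$. If $n_i\geq c+\deg Q_i$ then (\ref{recurrence}) expresses $\phi(z^\n\omega)$ through values in which $n_i$ is smaller and the other indices are unchanged. By induction, all values of $\phi$ lie in the $\Z_p[a_{ij}]$-module generated by those $\phi(z^\n\omega)$ for which $n_i<c+\deg Q_i$ for all $i$. There are only finitely many of these.
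\end{proof}

Admissibility will come from the same argument at a second place. Let $w\neq v$ be a place at which $\GG$ splits. There are infinitely many such places. For a hyperspecial subgroup $J_w\subseteq G_w$ we set $\HH_w=\Z[J_w\backslash G_w/J_w]$.

\begin{prop}\label{finite}
Let $k$ be any field, let $\theta:\HH_w\to k$ be a ring homomorphism and let $J=J_wJ^w$ be a compact open subgroup of $\GG(\A)$. The space of functions $f:\GG(\K)\backslash\GG(\A)/J\to k$ on which $\HH_w$ acts through $\theta$ is finite dimensional.
\end{prop}

\begin{proof}
We take $u=w$, fix $i$ and write $z=z_i$, $M=\MM_i(\K_w)$ and $N=\NN_i(\K_w)$. We claim that on $\Z[N\backslash G_w/J_w]$ left translation by $z$ satisfies an equation
\begin{equation}\label{Hecke_polynomial}
z^b+T_{b-1}z^{b-1}+\ldots+T_0=0\quad\mbox{with }T_j\in\HH_w.
\end{equation}
Choose a split maximal torus $T\subseteq M$ and a Borel subgroup $TU\subseteq MN$. For the claim we may assume that $J_w$ fixes a point of the apartment of $T$. Both $z$ and $\HH_w$ commute with the left action of $M$, hence act through the spherical Hecke algebra of $M$. By the Satake isomorphism the latter acts faithfully on $\Z[U\backslash G_w/J_w]=\Z[T/T\cap J_w]$. It suffices to prove (\ref{Hecke_polynomial}) in this ring.

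Write $[\mu]$ for the class of $\mu(\varpi_w)^{-1}$ and $\rho_w$ for the half sum of the roots in $U$. The image of $\HH_w\otimes\mathbb{Q}$ consists of the invariants of the Weyl group under the action $s*[\mu]=q_w^{\langle\rho_w,\mu-s\mu\rangle}[s\mu]$. For dominant $\mu$ the double coset of $\mu(\varpi_w)^{-1}$ maps to $[\mu]$ plus an integral combination of lower terms (cf.\ \cite{Gro}, \S3). Hence every invariant with integral coefficients comes from $\HH_w$. Since $\lambda_i$ is dominant all $s*[\lambda_i]$ have integral coefficients. Thus, the Hecke polynomial $\prod_s(X-s*[\lambda_i])$ proves the claim.

Write $T_j=\sum_hb_{jh}hJ_w$. For $x\in z^\n\Omega$ we obtain the relation $[z^bx]+\sum_{j,h}b_{jh}[z^jxh]=0$ in $\Z[\NN_i(\A)\backslash\GG(\A)/J]$. Apply Lemma \ref{cusp} to the union of $\Omega$ and the finitely many sets $\Omega h$. If $n_i$ exceeds a constant independent of $f$ then $f$ is constant on each of these double cosets. This gives $f(z^bx)+\sum_j\theta(T_j)f(z^jx)=0$. As in the previous proof, $f$ is determined by its values on a fixed finite set.
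\end{proof}

\begin{cor}\label{criterion}
Let $V\subseteq\Aut$ be a $G$-subrepresentation of finite length whose elements have integral exponents. Assume that $V$ is fixed by some $J_w$ as above and that $\HH_w$ acts on $V$ by scalars. Then $V$ has an admissible completion.
\end{cor}

\begin{proof}
By Proposition \ref{bounded} finitely many generators of $V$ take values in a common finite extension $E$ of $\Qp$. The $E$-valued functions in $V$ then form a model $V_E$ on which the supremum norm is finite and $G$-invariant. The ring $\HH_w$ preserves the unit ball $V_E^0$, hence acts on it through $\oo_E$. Moreover, $V$ is fixed by a compact open subgroup of $\GG(\A^v)$. Now $V_E^0/\varpi_EV_E^0$ embeds into the space of functions with values in the residue field of $E$. By Proposition \ref{finite} its invariants under any compact open subgroup of $G$ are finite dimensional.
\end{proof}


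\section{Standard representations}\label{section_3}

By Lemma \ref{model} all standard parabolic and Levi subgroups of $G$ are defined over $\K$, and the split centers of the latter are the same over $\K$ and over $K$. In particular, an unramified character of a standard Levi subgroup $M$ has the form $\prod_j|\chi_j|_K^{s_j}$ with $\K$-rational characters $\chi_j$. It therefore extends to a character of $\MM(\K)\backslash\MM(\A)$. We do not require cuspidal automorphic representations to be unitary.

We first globalize the discrete series. For a result of this kind by a different method see the appendix of Beuzart-Plessis to \cite{GHS}. Since we need arbitrary reductive groups we give a proof. Its second half is the argument of DeGeorge and Wallach (cf.\ \cite{DW}) in its usual form with pseudo-coefficients.

\begin{prop}\label{globalization}
Let $w\neq v$ be a place with a sufficiently large residue field at which $\GG$ splits. If $\tau$ is an essentially square integrable representation of $G$ then there is a cuspidal automorphic representation $\Pi$ of $\GG(\A)$ such that $\Pi_v\cong\tau$ and such that $\Pi_w$ is supercuspidal.
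\end{prop}

\begin{proof}
It suffices to realize some unramified twist of $\tau$. Let $\Xi\subseteq G$ be the group of all $\lambda(\varpi)$ with $\lambda$ a central cocharacter. We may assume that $\tau$ is a square integrable representation of $\bar{G}=G/\Xi$. The space $[\GG]=\GG(\K)\Xi\backslash\GG(\A)$ has finite volume. Choose a third place $u$. Since $\K^\times\varpi^\Z\backslash\A^\times$ is compact we may enlarge $\Omega$ so that $[\GG]$ is covered by the sets $z^\n\Omega$ with $n_i=0$ for all $i>e$.

Let $J_w$ be hyperspecial with pro-$p$ radical $J_w^+$. The finite reductive group $J_w/J_w^+$ has an irreducible cuspidal representation. Let $e_w$ be its central idempotent, viewed as a function on $G_w$. If $N$ is the unipotent radical of a proper parabolic subgroup of $G_w$ then $N\cap J_w$ maps onto the unipotent radical of a proper parabolic subgroup of $J_w/J_w^+$. Therefore, $e_w$ annihilates all smooth functions on $N\backslash G_w$. It follows that an irreducible representation of $G_w$ on which $e_w$ is non-zero is supercuspidal, and that a smooth function on $[\GG]$ which is fixed by $e_w$ is cuspidal.

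Fix a compact open subgroup $J'$ away from $u$, $v$ and $w$. Let $\C_m$ be the space of functions in $\Aut$ which are fixed by $\Xi$, $J_{u,m}$, $J'$ and $e_w$. Given a compact open subgroup $J_v\subseteq G$ put $J(m)=J_{u,m}J_vJ_w^+J'$ and assume $\Omega=\Omega J(0)$. By Lemma \ref{cusp} the elements of $\C_m^{J_v}$ vanish on $z^\n\Omega$ if $\max_in_i\geq m+c$. Thus, $\C_m$ is an admissible unitary representation of $\bar{G}$. We claim that there is a constant $\kappa>0$ with
\begin{equation}\label{limit}
\lim_{m\to\infty}\frac{\tr(f\,|\,\C_m)}{(J_{u,0}:J_{u,m})}=\kappa f(1)\quad\mbox{for all }f\in C_c^\infty(\bar{G}).
\end{equation}
Choose $J_v$ such that $f$ is biinvariant. Let $f_m$ be the tensor product of $f$, $e_w$ and the idempotents of $J_{u,m}$ and $J'$. Then $\tr(f\,|\,\C_m)$ is the sum of the diagonal entries of $f_m$ with respect to the basis of $L^2([\GG]/J(m))$ given by the points of $[\GG]/J(m)$. Each entry has complex absolute value at most $\|f\|_{L^1}$. For $y\in[\GG]/J(0)$ let $t_m(y)$ be the sum of the entries at the points above $y$, divided by $(J(0):J(m))$. Explicitly,
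\[
t_m(y)=\frac{1}{(J(0):J(m))}\int_y\;\sum_{\gamma\in\GG(\K)}f_m(g^{-1}\gamma g)\,dg.
\]
If $y$ is fixed and $m$ is large then only $\gamma=1$ contributes, and $t_m(y)=\mathrm{vol}(y)f_0(1)$. In order to prove (\ref{limit}) it remains to dominate $t_m$ by a summable function.

Choose a representative $x=z^\n\omega$ of $y$ and let $h=n_i$ be the largest entry of $\n$. Apart from finitely many $y$ we have $h>c$. If $h\geq m+c$ then $t_m(y)=0$. Otherwise, set $\Gamma=x^{-1}\GG(\K)\Xi x\cap J(0)$ and $N'=x^{-1}\NN_i(\A)x=\omega^{-1}\NN_i(\A)\omega$. The number of points above $y$ is $(J(0):J(m))/(\Gamma:\Gamma\cap J(m))$. Lemma \ref{cusp} gives $N'\cap J(0)\subseteq\Gamma J(h-c)$. Since $h-c<m$ we obtain
\[
(\Gamma:\Gamma\cap J(m))\geq(N'\cap J(0):N'\cap J(h-c))\geq\epsilon q_u^h
\]
where $\epsilon>0$ is independent of $y$ and $m$ because $\Omega$ is compact and $\dim\NN_i\geq 1$. Thus, $|t_m(y)|_\infty\leq\epsilon^{-1}\|f\|_{L^1}q_u^{-h}$. The number of $y$ with a given $h$ grows at most polynomially. This proves (\ref{limit}).

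Let $\pi$ be a non-tempered irreducible unitary representation of $\bar{G}$. It is not weakly contained in $L^2(\bar{G})$ (cf.\ \cite{CHH}). Hence there is $\beta\in C_c^\infty(\bar{G})$ whose operator norm is $1$ on $\pi$ and $a<1$ on $L^2(\bar{G})$. For all $l\geq 1$ the multiplicity of $\pi$ in $\C_m$ is at most $\tr((\beta^*\beta)^l\,|\,\C_m)$, and $(\beta^*\beta)^l(1)\leq a^{2l-2}\|\beta\|_{L^2}^2$. By (\ref{limit}) the multiplicity is $o((J_{u,0}:J_{u,m}))$.

By the trace Paley-Wiener theorem there is $f\in C_c^\infty(\bar{G})$ which has trace one on the finitely many unramified twists of $\tau$ trivial on $\Xi$, and trace zero on all other standard representations of $\bar{G}$ (cf.\ \cite{BDK}). The Plancherel formula gives $f(1)>0$ (cf.\ \cite{Wal}). Any other irreducible representation on which $f$ has non-zero trace is non-tempered and has the supercuspidal support of one of these twists. There are only finitely many of them. Therefore, (\ref{limit}) implies that a twist of $\tau$ occurs in $\C_m$ for large $m$. Now project onto a suitable irreducible summand of the space of cusp forms on $[\GG]$.
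\end{proof}

\begin{lem}\label{twist}
For any place $w\neq v$ there are finite order characters $\eta$ of $\K^\times\backslash\A^\times$ which are trivial on $K^\times$ and whose restrictions to $\oo_w^\times$ have arbitrarily large order.
\end{lem}

\begin{proof}
The profinite group $\K^\times\backslash(\A^v)^\times$ contains the infinite torsion free group $1+\varpi_w\oo_w$.
\end{proof}

Let $\PP=\MM\NN$ be a standard parabolic subgroup and let $\Pi$ be a cuspidal automorphic representation of $\MM(\A)$. For a complex parameter $\lambda$ let $\Pi_\lambda$ be the corresponding unramified twist. Given a vector $\varphi$ in the representation of $\GG(\A)$ induced from $\Pi$ we have the Eisenstein series $\Eis(\varphi,\lambda)$. We also have the intertwining operators $\mathcal{M}(s,\lambda)$ where $s$ runs through the Weyl elements which are minimal in their cosets modulo the Weyl group of $\MM$ and for which $s\MM s^{-1}$ is standard. All of these are meromorphic in $\lambda$. We shall use the following facts from \cite{MW2}.
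\begin{itemize}
\item[(E1)]The constant term of $\Eis(\varphi,\lambda)$ along a standard parabolic subgroup $\MM'\NN'$ is a sum of Eisenstein series on $\MM'$ attached to the vectors $\mathcal{M}(s,\lambda)\varphi$ for certain $s$ with $s\MM s^{-1}\subseteq\MM'$. Along $\PP$ it is the sum of the $\mathcal{M}(s,\lambda)\varphi$ with $s\MM s^{-1}=\MM$ (cf.\ II.1.7).
\item[(E2)]The Eisenstein series is holomorphic wherever all $\mathcal{M}(s,\lambda)$ are. Each of these is a product of intertwining operators of corank one, indexed by the reduced roots of $\PP$ which $s$ makes negative (cf.\ IV.1.9, IV.1.10 and IV.4.1).
\item[(E3)]In corank one the intertwining operator is holomorphic on the closed positive chamber unless the non-trivial element $s$ normalizes $\MM$ and $s\Pi$ is an unramified twist of $\Pi$ (cf.\ IV.1.11 and IV.3.12).
\end{itemize}

\begin{prop}\label{induced}
Let $P=MN$ be a parabolic subgroup of $G$. Let $\tau$ be an essentially square integrable representation of $M$ such that $|\omega_\tau|_\infty$ lies in the closed positive chamber of $P$. If $(M,\tau)$ is bounded then $i_P\tau$ has an admissible completion.
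\end{prop}

\begin{proof}
We may assume that $P$ is standard. Proposition \ref{globalization}, applied to $\MM$, gives a cuspidal representation $\Pi$ with $\Pi_v\cong\tau$. The real part of $\Pi$ is determined by its central character on $A_M$, hence lies in the closed positive chamber.

Fix a place $w\neq v$ and let $A^0$ be the maximal compact subgroup of the group of $\K_w$-points of the $\K$-split center of $\MM$. Let $\chi$ be the determinant of $\MM$ on $\mathrm{Lie}(\NN)$. It is strictly dominant for $\PP$. Thus, $s\chi\neq\chi$ on the split center for every $s\neq 1$ normalizing $\MM$. If $\eta$ is as in Lemma \ref{twist} and of sufficiently large order on $\oo_w^\times$ then the order of $\eta\circ(\chi/s\chi)$ on $A^0$ exceeds that of $s\omega_\Pi/\omega_\Pi$. Replacing $\Pi$ by $\Pi\otimes(\eta\circ\chi)$ does not change $\Pi_v$ and gives
\begin{equation}\label{regular}
s\omega_\Pi|_{A^0}\neq\omega_\Pi|_{A^0}\quad\mbox{for all }s\neq 1\mbox{ with }s\MM s^{-1}=\MM.
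\end{equation}
At $\lambda=0$ each corank one factor in (E2) is evaluated in its closed positive chamber, and (\ref{regular}) excludes the exception in (E3). Therefore, $\varphi\mapsto\Eis(\varphi,0)$ is a well-defined $\GG(\A)$-equivariant map into $\Aut$. It is injective. Indeed, by (E1) and (\ref{regular}) we recover $\varphi$ as the component of the constant term along $\PP$ on which $A^0$ acts from the left through $\omega_\Pi$.

Fixing a non-zero pure tensor away from $v$ we obtain an embedding $i_P\tau\hookrightarrow\Aut$. At almost all split places the tensor is spherical and the spherical Hecke algebra acts by scalars. It remains to check that the exponents are integral. Let $u=v$. Left translation by $z_i$ multiplies the term of index $s$ in the constant term of $\Eis(\varphi,\lambda)$ along $\PP_i$ by
\[
a_s(\lambda)=\omega_{\Pi_\lambda}(s^{-1}z_is)\,d(z_i)^{1/2}.
\]
Thus, (\ref{recurrence}) holds for the polynomial $\prod_s(X-a_s(\lambda))$ in the range of convergence. By analytic continuation it holds at $\lambda=0$. Since $s^{-1}z_is\in A_M$ and since $(M,\tau)$ is bounded we have $|a_s(0)|\leq 1$. Now apply Corollary \ref{criterion}.
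\end{proof}

\begin{thm}\label{main_standard}
Let $\GG$ be a connected reductive group over a local field $K$ of characteristic $p$. For a standard representation $V$ of $G$ the following are equivalent.
\begin{itemize}
\item[(i)]$V$ has an admissible completion.
\item[(ii)]$V$ is integral.
\item[(iii)]$V$ is locally integral.
\item[(iv)]The discrete support of $V$ is bounded.
\end{itemize}
\end{thm}

\begin{proof}
We know that (i) implies (ii) and that (ii) implies (iii). By Lemma \ref{necessary} (ii), (iii) implies (iv). Finally, let $V=i_{P'}\tau'$ have the bounded discrete support $(M,\tau)$ and let $P\subseteq P'$ be a parabolic subgroup with Levi factor $M$. Then $V$ is a direct summand of $i_P\tau$, and $|\omega_\tau|_\infty$ lies in the closed positive chamber of $P$. The norm in Proposition \ref{induced} restricts to a norm on $V$ as required in (i).
\end{proof}


\section{General linear groups}\label{section_4}

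Now let $\GG=\GL_n$. We use Zelevinsky's classification and write $Z(\mathfrak{m})$ for the irreducible representation attached to a multisegment $\mathfrak{m}=\{\Delta_1,\ldots,\Delta_k\}$. Assume that $\Delta_i$ consists of $l_i$ supercuspidal representations of $\GL_{n_i}(K)$. The highest derivative of $Z(\mathfrak{m})$ is irreducible and is obtained by shortening each segment by one (cf.\ \cite{Zel}, Theorem 8.1). Therefore, the orders of the successive highest derivatives of $Z(\mathfrak{m})$ are the numbers $k_j=\sum_{l_i\geq j}n_i$. We call $(k_1,k_2,\ldots)$ the {\it type} of $Z(\mathfrak{m})$.

\begin{lem}\label{type}
Any irreducible subquotient of $Z(\Delta_1)\times\ldots\times Z(\Delta_k)$ which has the type of $Z(\mathfrak{m})$ is isomorphic to $Z(\mathfrak{m})$.
\end{lem}

\begin{proof}
Its multisegment arises from $\mathfrak{m}$ by repeatedly replacing two linked segments by their union and their intersection (cf.\ \cite{Zel}, Theorem 7.1). Each step strictly increases $\sum_in_il_i^2=\sum_j(2j-1)k_j$.
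\end{proof}

The next result is based on the Fourier expansion of Piatetski-Shapiro and Shalika. For the Fourier coefficients of the discrete spectrum compare \cite{JL}.

\begin{prop}\label{same_type}
Let $\Pi\neq 0$ be a $\GL_n(\A)$-subrepresentation of $\Aut$. Assume that for two places $u\in\{v,w\}$ the restriction of $\Pi$ to $G_u$ is a sum of copies of an irreducible representation $\pi_u$. Then $\pi_v$ and $\pi_w$ have the same type.
\end{prop}

\begin{proof}
Fix a non-trivial character $\psi$ of $\K\backslash\A$. For $1\leq j\leq n$ let $\mathbb{U}_j$ be the group of upper unitriangular matrices whose first $n-j+1$ columns are those of the identity. Put
\[
\phi_j(g)=\int_{\mathbb{U}_j(\K)\backslash\mathbb{U}_j(\A)}\phi(yg)\,\psi(y_{n-j+1,n-j+2}+\ldots+y_{n-1,n})^{-1}dy
\]
and $\ell_j(\phi)=\phi_j(1)$, so that $\phi_1=\phi$. For $j<n$ we have $\mathbb{U}_{j+1}=\mathbb{U}_j\rtimes\mathbb{V}_j$ where $\mathbb{V}_j$ is the vector group in column $n-j+1$. The non-constant Fourier coefficients of $\phi_j$ on $\mathbb{V}_j(\K)\backslash\mathbb{V}_j(\A)$ are the numbers $\ell_{j+1}(\gamma\phi)$ with $\gamma\in\GL_{n-j}(\K)$.

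Let $u\in\{v,w\}$ and let $l$ be the order of the highest derivative of $\pi_u$. We claim that $l$ is the largest $j$ for which $\ell_j$ is non-zero on $\Pi$. We use the functors $\Phi^\pm$ and $\Psi^-$ for the mirabolic subgroups at $u$. They are exact, we have $\Phi^-\Phi^+\cong\mathrm{id}$ and $\Psi^-\Phi^+=0$, and $\Phi^+\Phi^-$ is a subfunctor of the identity (cf.\ \cite{BZ}, Proposition 3.2). The functional $\ell_j$ factors through $(\Phi^-)^{j-1}\Pi$, hence vanishes for $j>l$.

Consider the non-zero subspace $\Pi^\circ=(\Phi^+)^{l-1}(\Phi^-)^{l-1}\Pi$ of $\Pi$. It is stable under the mirabolic subgroup at $u$ and, by functoriality, under $\GL_n(\A^u)$. We show by induction that $\ell_j$ is non-zero on $\Pi^\circ$ for $j\leq l$. For $j=1$ this holds because $\GL_n(\K)\GL_n(\A^u)$ is dense in $\GL_n(\A)$. Assume it holds for some $j<l$. Since $\Psi^-(\Phi^-)^{j-1}\Pi^\circ=0$ the functional $\ell_j$ on $\Pi^\circ$ is not invariant under $\mathbb{V}_j(\K_u)$. Thus, there is $\phi\in\Pi^\circ$ such that $\phi_j$ is not constant on $\mathbb{V}_j(\A)$. Then $\ell_{j+1}(\gamma\phi)\neq 0$ for some $\gamma\in\GL_{n-j}(\K)$. As $\gamma$ lies in the mirabolic subgroup we have $\gamma\phi\in\Pi^\circ$. This proves the claim.

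In particular, $l$ is the same for $v$ and $w$. If $l=n$ we are done. Otherwise, $\phi_{l+1}=0$ for all $\phi\in\Pi$, so that $\phi_l$ is left invariant under $\mathbb{V}_l(\A)$. The restrictions of the $\phi_l$ to $\GL_{n-l}(\A)$ form a non-zero invariant space of smooth functions on $\GL_{n-l}(\K)\backslash\GL_{n-l}(\A)$. Up to a power of $|\det|_{\K_u}$ it is a quotient of $\Psi^-(\Phi^-)^{l-1}\Pi$ for both places $u$. Hence it is a sum of copies of a twist of the highest derivative of $\pi_u$. We conclude by induction on $n$.
\end{proof}

\begin{prop}\label{embedding}
For every irreducible representation $V$ of $\GL_n(K)$ there is an embedding $V\hookrightarrow\Aut$ whose image, at almost all places, is spherical and is acted on by the spherical Hecke algebra through scalars.
\end{prop}

\begin{proof}
Write $V=Z(\mathfrak{m})$ as above and $\Delta_i=[\sigma_i\nu^{(1-l_i)/2},\sigma_i\nu^{(l_i-1)/2}]$ with $\nu=|\det|_K$. By Proposition \ref{globalization} there are a place $w$ and cuspidal representations $\Sigma_i$ of $\GL_{n_i}(\A)$ such that $\Sigma_{i,v}\cong\sigma_i$ and such that $\Sigma_{i,w}$ is supercuspidal. By Lemma \ref{twist} we may assume that no two of the $\Sigma_{i,w}$ are unramified twists of each other.

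By \cite{MW1} there is an irreducible space $\Pi_i$ of automorphic forms on $\GL_{n_il_i}(\A)$ whose local components are the Langlands quotients of the local components of $\Sigma_i\nu^{(l_i-1)/2}\times\ldots\times\Sigma_i\nu^{(1-l_i)/2}$. In particular, $\Pi_{i,v}\cong Z(\Delta_i)$, and similarly at $w$. Put $\I_u=\Pi_{1,u}\times\ldots\times\Pi_{k,u}$. The segments at $w$ are unlinked. Therefore, $\I_w$ is irreducible and has the type of $V$ (cf.\ \cite{Zel}, Theorem 4.2).

Fix a non-zero pure tensor away from $v$ and $w$. For $\varphi\in\I=\I_v\otimes\I_w$ we then have the Eisenstein series $\Eis(\varphi,\lambda)$ attached to $\Pi_1\otimes\ldots\otimes\Pi_k$. It is meromorphic in $\lambda\in\mathbb{C}^k$ (cf.\ \cite{BL}). If $\varphi\neq 0$ then it is not identically zero because for generic $\lambda$ the vector $\varphi$ can be recovered from its constant term. Since $\I$ has countable dimension there is a line $\lambda=t\lambda_0$ to which all of these series restrict meromorphically and on which they do not all vanish.

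We claim that their orders at $t=0$ are bounded below. Realize the twisted actions $\pi_t$ of $G_v\times G_w$ on the fixed space $\I$, and let $\varphi_1,\ldots,\varphi_a$ generate $\pi_0$. For any compact open subgroup $J$ the space $\I^J$ has a basis of vectors $\pi_0(h)\varphi_j$ with $h$ left $J$-invariant and compactly supported. The vectors $\pi_t(h)\varphi_j$ then form a holomorphically varying basis of $\I^J$ near $t=0$, and $\Eis(\pi_t(h)\varphi_j,t\lambda_0)=h\,\Eis(\varphi_j,t\lambda_0)$. Thus, the smallest order $b$ is attained by one of the $\varphi_j$. It follows that
\[
\varphi\mapsto\lim_{t\to 0}t^{-b}\,\Eis(\varphi,t\lambda_0)
\]
is a non-zero $G_v\times G_w$-equivariant map $\I\to\Aut$. At almost all places its image is spherical with a scalar Hecke action.

As $\I_w$ is irreducible the image has the form $Y\otimes\I_w$ for a non-zero quotient $Y$ of $\I_v$. Let $\pi$ be an irreducible subrepresentation of $Y$. Proposition \ref{same_type} applies to the $\GL_n(\A)$-span of $\pi\otimes\I_w$ in $\Aut$. Hence $\pi$ has the type of $\I_w$, and Lemma \ref{type} gives $\pi\cong V$.
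\end{proof}

\begin{thm}\label{main_GLn}
Let $K$ be a local field of characteristic $p$. For an irreducible representation $V$ of $\GL_n(K)$ the following are equivalent.
\begin{itemize}
\item[(i)]$V$ has an admissible completion.
\item[(ii)]$V$ is integral.
\item[(iii)]$V$ is locally integral.
\item[(iv)]The slope vector of the supercuspidal support of $V$ lies in the convex hull of $S_n\rho$.
\end{itemize}
\end{thm}

\begin{proof}
In view of Lemma \ref{polytope} we only need to show that (iv) implies (i). Embed $V$ into $\Aut$ as in Proposition \ref{embedding}. Let $u=v$ and $N=\NN_i(K)$. The Jacquet module $V_N$ has finite length. By Lemma \ref{necessary} (i) the minimal polynomial $Q_i$ of $z_i$ on $V_N$ lies in $\Zpb[X]$. Write $g\in\GL_n(\A)$ as $g=g^vg_v$ with $g^v\in\GL_n(\A^v)$ and $g_v\in G$. The functional $\phi\mapsto\phi_{\PP_i}(g^v)$ on $V$ factors through $V_N$, and $\phi_{\PP_i}(z_i^jg)$ is its value on $z_i^jg_v\phi$. Hence (\ref{recurrence}) holds for $Q_i$, and Corollary \ref{criterion} applies.
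\end{proof}


\section{Local fields of characteristic zero}\label{section_5}

We now assume that $K$ is a finite extension of $\Qp$ of degree $r$. The proof of the following lemma uses Arsovski's idea of interpolating at the powers of $1+T$ in $\Fp[T]$ (cf.\ \cite{Ars}).

\begin{lem}\label{Kakeya}
Let $a$ and $k\leq l$ be positive integers with $p^l>ak(p-1)p^{k-1}$. Modulo $p$ the characteristic function of $p^k\Z_p^a$ is a linear combination of the characteristic functions of the sets
\[
\{x\in\Z_p^a\;|\;c_1x_1+\ldots+c_ax_a\equiv b\bmod p^l\}\quad\mbox{with }c\in\Z^a\mbox{ and }b\in\Z.
\]
\end{lem}

\begin{proof}
Let $\mu:(\Z/p^l\Z)^a\to\Fp$ have sum zero on each of these sets. By duality we need to show that it has sum zero on $p^k(\Z/p^l\Z)^a$. Put $f=\sum_x\mu(x)Y_1^{x_1}\cdots Y_a^{x_a}$ with exponents $0\leq x_i<p^l$, and let $\zeta=1+T\in\Fp[T]$. By assumption $f(\zeta^{c_1},\ldots,\zeta^{c_a})$ is divisible by $\zeta^{p^l}-1=T^{p^l}$ for all $c\in\Z_{\geq 0}^a$.

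Let $Q(Y)=\prod_{0\leq j<p^k}(Y-\zeta^j)$, and let $R\in\Fp[T][Y_1,\ldots,Y_a]$ be the remainder of $f$ upon division by $Q(Y_1),\ldots,Q(Y_a)$. It has degree less than $p^k$ in each variable and agrees with $f$ at the points $(\zeta^{c_1},\ldots,\zeta^{c_a})$ with $0\leq c_i<p^k$. If $p^e$ is the exact power of $p$ dividing $i-j$ then $\zeta^i-\zeta^j$ has $T$-adic valuation $p^e$. Therefore, $Q'(\zeta^j)$ has valuation
\[
\sum_{e=0}^{k-1}p^e(p-1)p^{k-1-e}=k(p-1)p^{k-1}.
\]
By Lagrange interpolation all coefficients of $R$ have valuation at least $p^l-ak(p-1)p^{k-1}>0$. On the other hand, $Q\equiv Y^{p^k}-1$ modulo $T$. Hence the constant coefficient of $R$ is congruent modulo $T$ to the sum of $\mu$ over $p^k(\Z/p^l\Z)^a$.
\end{proof}

Given an unramified character $\xi$ of $K^\times$ let $V_\xi$ be the space of locally constant functions $f:K^n\setminus\{0\}\to\Qpb$ satisfying $f(ax)=\xi(a)^nf(x)$ for all $a\in K^\times$. The group $\GL_n(K)$ acts by
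\[
(gf)(x)=\xi(\det g)f(g^{-1}x).
\]
Define $s\in\mathbb{Q}$ by $|\xi(\varpi)|=|q|^s$. Every rational number occurs in this way.

\begin{thm}\label{main_counterexample}
Let $n\geq 3$ and let $k\geq 2$ be an integer with $p^k>2rk(p-1)$. If
\[
0<s<\frac{1}{2r(k-1)}
\]
then the representation $V_\xi$ of $\GL_n(K)$ is irreducible, unramified and locally integral, but it is not integral.
\end{thm}

\begin{proof}
Evaluation at the first basis vector identifies $V_\xi$ with the unnormalized induction of the unramified character $g\mapsto\xi(\det g)\xi(g_{11})^{-n}$ from the parabolic subgroup of type $(1,n-1)$. The slope vector of its supercuspidal support is
\[
x=-\rho+s(n-1,-1,\ldots,-1).
\]
The two segments involved can only be linked if $x_1=x_2-1$ or $x_1=x_n+1$, i.e.\ if $s=0$ or $s=1$. Hence $V_\xi$ is irreducible. For $s=0$ and $s=1$ the vector $x$ lies in $S_n\rho$. For $0<s<1$ it therefore lies in the convex hull, and $V_\xi$ is locally integral by Lemma \ref{necessary} (i).

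Assume that $V_\xi$ has an invariant norm. We embed $C_c^\infty(K^{n-1})$ into $V_\xi$ by sending $\varphi$ to the function $f$ with $f(y,1)=\varphi(y)$ and $f(y,0)=0$. For a compact open set $X\subseteq K^2$ let $[X]\in V_\xi$ be the image of the characteristic function of $X\times\oo^{n-3}$. An affine transformation $y\mapsto hy+b$ of $K^2$, viewed as an element of $\GL_n(K)$, sends $[X]$ to $\xi(\det h)[hX+b]$. Normalizing $\|[\oo^2]\|=1$ we obtain
\begin{equation}\label{size}
\|[b+\Lambda]\|=(\oo^2:\Lambda)^s
\end{equation}
for all $\oo$-lattices $\Lambda\subseteq\oo^2$ and all $b\in K^2$.

Put $l=2k-1$ and apply Lemma \ref{Kakeya} to $\oo^2\cong\Z_p^{2r}$. Its hypothesis is our assumption on $k$. Any $\Z_p$-linear form on $\oo^2$ factors through an $\oo$-linear form $\oo^2\to\oo$ because $\mathrm{Hom}_{\Z_p}(\oo,\Z_p)$ is free of rank one over $\oo$. Therefore, each of the sets in the lemma is a disjoint union of cosets of an $\oo$-lattice of index at most $p^{lr}$. We obtain an identity
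\[
[p^k\oo^2]=f_1+pf_2
\]
where $f_1$ is a $\Z$-linear combination of vectors $[b+\Lambda]$ with $(\oo^2:\Lambda)\leq p^{lr}$ and where $f_2$ is a $\Z$-linear combination of vectors $[b+p^l\oo^2]$. By (\ref{size}) and the ultrametric inequality,
\[
p^{2krs}\leq\max(p^{lrs},p^{2lrs-1}).
\]
However, $lrs<2krs$ because $s>0$, and $2lrs-1<2krs$ because $2(k-1)rs<1$. This is a contradiction.
\end{proof}

For $K=\Qp$ with $p$ odd one may take $k=2$, so that the theorem applies whenever $0<s<1/2$. Together with Theorem \ref{main_GLn} we obtain the following answer to the question of Dat and Vign\'eras.

\begin{cor}\label{dichotomy}
Let $K$ be any non-archimedean local field of residue characteristic $p$ and let $n\geq 3$. Every locally integral irreducible representation of $\GL_n(K)$ is integral if and only if $K$ has characteristic $p$.\hfill$\Box$
\end{cor}

\begin{rem}\label{Hecke_remark}
Let $V$ be a model over $E$ of a representation as in Theorem \ref{main_counterexample} and let $I$ be a pro-$p$ Iwahori subgroup. There are $H_I$-stable lattices $M\subseteq V^I$. For each of them the image of $\oo_E[G/I]\otimes_{H_I}M\to V$ contains a line, hence is all of $V$ by irreducibility. On the other hand, the algebra $H_I$ and the module $V^I$ depend only on $n$, $\xi(\varpi)$ and the residue field of $K$. Over the field $\mathbb{F}_q(\!(t)\!)$ the same Hecke module belongs to an integral representation by Theorem \ref{main_GLn}. Thus, integrality cannot be decided from the pro-$p$ Iwahori-Hecke module alone.
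\end{rem}


\end{document}
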